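\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Farthest Without Randomness:\\
Deterministic Dynamic Diameter and Neighbor Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give deterministic algorithms that maintain an approximate diameter
pair of at most $n$ points in $\R^d$ under insertions and deletions.
For fixed $1<c<\sqrt2$ and $\eta>0$, factor $c$ takes worst-case update
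time $n^{2/c^2-1+\eta}\poly_{c,\eta}(d)$ and space
$n^{2/c^2+\eta}\poly_{c,\eta}(d)$. Up to $\eta$, these are the exponents
that Hajiaghayi and Monemizadeh~\cite{hm} obtain with a Monte Carlo
structure for a prescribed number of updates. For $d=n^{o(1)}$ our whole
overhead is $n^{o(1)}$. At factor exactly $\sqrt2$, we replace their
randomized update time $\widetilde O(d^{19})$ by a deterministic
$\widetilde O(d^8)$.

The same structures answer farthest-neighbor queries on the changing
set. The method also gives a deterministic, fully dynamic near-neighbor
structure for every factor $c>1$, with exponent $1/(2c^2-1)+\eta$. This
matches the exponent of randomized data-dependent hashing.

The main step splits any point set, in almost-linear time, into a few
clusters and many small groups of nearly orthogonal vectors. The groups
let us choose filters whose buckets are all small, and they serve as
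distance witnesses under deletions.
\end{abstract}

\section{Introduction}

The diameter is the simplest measure of how spread out a point set is.
Finding a point far from a given one is a basic step in algorithms for
enclosing balls, clustering, and diverse selection. In high dimensions
both tasks are usually solved approximately, and when the set keeps
changing one wants to solve them without reading all of it again.

Let $P\subset\R^d$ be finite. A \emph{factor-$c$ diameter pair} is a
pair $p,p'\in P$ with $\|p-p'\|\ge\diam(P)/c$. A \emph{factor-$c$
farthest neighbor} of $q\in\R^d$ is a point of $P$ whose distance from
$q$ is at least $1/c$ times the largest such distance. We consider both
problems when single points are inserted and deleted.

\paragraph{Why determinism matters.}
A dynamic structure is often a subroutine whose next update is computed
from its last answer. A randomized structure needs a separate analysis
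for such a caller. Even then, it either errs with some probability or
is occasionally slow. A deterministic worst-case bound holds for every
operation of every sequence, however long and however chosen.

\paragraph{Previous dynamic bounds.}
Indyk~\cite{indyk03} obtained update exponent $1/c^2$ with random
projections. The method of Chan and Pathak~\cite{cp} gives factor
$\sqrt2+\eps$ in $O_\eps(d\log n)$ expected amortized time against an
oblivious adversary. Banihashem et al.~\cite{bgg} obtain factor $2$
against an adaptive one.

The best bounds for $c\le\sqrt2$ are due to Hajiaghayi and
Monemizadeh~\cite{hm}. Their main theorem has worst-case update time
$n^{2/c^2-1}\poly_c(d,\log(2nt/\delta))$ and space exponent $2/c^2$.
It is correct for the first $t$ updates with probability $1-\delta$.
They also give an always-correct variant, which loses a factor
$n^{o(1)}$ and whose time bound is expected and amortized. We know of no
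earlier deterministic structure for $c<\sqrt2$ with update time
$n^{1-\Omega(1)}\poly(d)$. This raises the following question.
\begin{center}
\fbox{\begin{minipage}{.9\linewidth}
Can the update exponent $2/c^2-1$ be reached on every single update,
with no error and no random bits?
\end{minipage}}
\end{center}
We show that it can, up to an arbitrarily small additive term.

\subsection{Main results}

Throughout, $n\ge2$ bounds the number of points present at one time.
We use the arithmetic RAM of~\cite{hm} without its random bits
(Section~\ref{sec:model}). No bound depends on the number of updates or
on the spread of the coordinates. The current pair is stored, so it can
be read in constant time.

\begin{theorem}[Deterministic dynamic diameter below $\sqrt2$]
\label{thm:main}
Fix $1<c<\sqrt2$ and $\eta>0$. A deterministic fully dynamic structure
maintains a factor-$c$ diameter pair with worst-case update time
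$n^{2/c^2-1+\eta}\poly_{c,\eta}(d)$ and space
$n^{2/c^2+\eta}\poly_{c,\eta}(d)$.
\end{theorem}

At the endpoint no filters are needed, and the deterministic structure
is faster than the randomized one. Table~\ref{tab:compare} compares
both results with earlier work.

\begin{theorem}[Factor exactly $\sqrt2$]
\label{thm:endpoint}
A deterministic fully dynamic structure maintains a factor-$\sqrt2$
diameter pair with worst-case update time $O(d^8\log^7n)$ and space
$O(nd^5\log^3n)$. It finds a factor-$\sqrt2$ farthest neighbor of any
query in time $O(d^6\log^4n)$.
\end{theorem}

\begin{table}[t]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Factor & Source & Update time & Guarantee\\
\midrule
$c<\sqrt2$ & \cite{indyk03} & $n^{1/c^2}$ & Monte Carlo, amortized\\
 & \cite[Theorem 1.1]{hm} & $n^{2/c^2-1}$ & Monte Carlo, worst case, $t$ updates\\
 & \cite[Theorem 1.3]{hm} & $n^{2/c^2-1+o(1)}$ & Las Vegas, expected amortized\\
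 & Theorem~\ref{thm:main} & $n^{2/c^2-1+\eta}$ & deterministic, worst case\\
\midrule
$\sqrt2$ & \cite[Theorem 1.2]{hm} & $d^{19}\log^{18}(dnt/\delta)$ & Monte Carlo, worst case, $t$ updates\\
 & Theorem~\ref{thm:endpoint} & $d^8\log^7n$ & deterministic, worst case\\
\bottomrule
\end{tabular}
\caption{Fully dynamic diameter. The first four rows omit polynomial
factors in $d$ and in logarithmic parameters.}
\label{tab:compare}
\end{table}

\paragraph{Time--space tradeoffs and arbitrary queries.}
For $0<g<1$, call a pair $\sigma,\tau\ge0$ \emph{$g$-admissible} if
\[
 \sqrt\tau+g\sqrt\sigma=\sqrt{1-g^2}.
\]
The balanced pair is $\sigma=\tau=(1-g)/(1+g)$. For $g=c^2-1$ this
value is $2/c^2-1$, so Theorem~\ref{thm:main} is a case of the next
result. The farthest-neighbor structures stated in~\cite{hm} are for
fixed sets; ours allows updates.

\begin{theorem}[Dynamic farthest neighbors]
\label{thm:far}
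Fix $1<c<\sqrt2$, $\eta>0$, and a $(c^2-1)$-admissible pair
$\sigma,\tau$. A deterministic fully dynamic structure finds factor-$c$
farthest neighbors with worst-case update time $n^{\sigma+\eta}$,
query time $n^{\tau+\eta}$, and space $n^{1+\sigma+\eta}$, each
multiplied by $\poly_{c,\eta}(d)$. In the same space, a factor-$c$
diameter pair can be maintained with worst-case update time
$n^{\max\{\sigma,\tau\}+\eta}\poly_{c,\eta}(d)$.
\end{theorem}

In the $(c,r)$-near-neighbor problem, a query within distance $r$ of
$P$ must be answered by a point of $P$ within distance $cr$. For this
result only, we allow the floor function.

\begin{theorem}[Dynamic near neighbors]
\label{thm:near}
Fix $c>1$, $\eta>0$, and a $(1-1/c^2)$-admissible pair $\sigma,\tau$.
The Euclidean $(c,r)$-near-neighbor problem has a deterministic fully
dynamic structure with the update, query, and space bounds of
Theorem~\ref{thm:far}. In particular, one can take
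$\sigma=\tau=1/(2c^2-1)$.
\end{theorem}

This is the randomized tradeoff curve of Andoni, Laarhoven,
Razenshteyn, and Waingarten~\cite{alrw}.

\begin{corollary}[Subpolynomial overhead]
\label{cor:overhead}
The polynomials in Theorems~\ref{thm:main}, \ref{thm:far},
and~\ref{thm:near} have degree $O_c(\eta^{-8})$ for $\eta\le1$.
If $d=n^{o(1)}$, the factor $n^\eta\poly_{c,\eta}(d)$ can be replaced by
$n^{O_c(\gamma)}$, where $\gamma=(\log(d\log n)/\log n)^{1/9}=o(1)$.
\end{corollary}

\paragraph{Limits of the results.}
We do not lower the exponent $2/c^2-1$. Section~\ref{sec:limits} shows
that doing so, even with randomness, would beat the optimal hashing
exponent for near-neighbor search on random inputs. The randomized
structures of~\cite{hm} keep two advantages for $c<\sqrt2$. Their Monte
Carlo bound has no factor $n^\eta$, and its degree in $d$ depends only
on $c$. Also, close to linear space they use function inversion to get
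below the admissible curve, and we do not derandomize that improvement.

\subsection{Related work}

\paragraph{Geometric reductions.}
Goel, Indyk, and Varadarajan~\cite{giv} search for farthest points from
the center of an enclosing ball. Two observations that we use
throughout are from~\cite{hm}. A set of large variance contains a far
point for every query. A point that beats this witness by a factor $c$
has correlation at least $c^2-1$ with the reversed query direction.
Our endpoint structure follows their chain of cores, with means in
place of centerpoints. Andoni, Jiang, and Zharkov~\cite{ajz} treat the
static Hamming problem through a regularity lemma.

\paragraph{Filters and clusters.}
Spherical filters and their tradeoffs come
from~\cite{bdgl,christiani,alrw}. Removing dense clusters between
rounds of filtering is the method of Andoni and
Razenshteyn~\cite{ar,alrw}. They use it to improve an exponent. For
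farthest neighbors that exponent is already reached by random filters,
and we use cluster removal to eliminate the randomness.

\paragraph{Search with less randomness.}
Pagh~\cite{pagh}, Ahle~\cite{ahle}, and Wei~\cite{wei} build filters
that never miss a near pair, with query time bounded in expectation.
Like Ahle and Wei, we construct a covering family by exhaustive work in
a small dimension. Few fully deterministic structures are known.
Indyk~\cite{indyk00} gives factor $3+\eps$ for Hamming near neighbors
in polynomial space; see~\cite[Section 3]{air}. Krauthgamer,
Petruschka, and Petruschka~\cite{kpp} give factor
$O(\eps^{-2}\log\log n)$ in space about $n^{1+\eps}$. Both have query
time $\poly(d,\log n)$, which Theorem~\ref{thm:near} does not reach.
The deterministic subquadratic algorithms of~\cite{kkko,acw} are
offline. A recent deterministic dynamic structure for approximate
enclosing balls has worst-case update time
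$O(d\eps^{-3}\log n)$~\cite[Theorem 6.1]{meb}.

\section{Our approach and techniques}

A filter structure must do two things. It must bring every query
together with its target, and it must keep the query away from most
other points. The first can be guaranteed by a covering family. The
second is the obstacle to determinism, because it is a condition on the
data and on all queries at once. We replace it by a condition on the
data alone: \emph{every} bucket is small.

\subsection{Groups that bound every bucket}

Let $s$ be a large power of $d\log n$. Suppose that the points are
divided into groups of $s$ vectors with small pairwise inner products.
Take filters that each hold a given vector with probability about $1/s$.
Such a filter is very unlikely to hold many members of one group,
because their sum would have an unusually large projection. There are
few small subsets of groups, so we can list all these bad events and
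control them by conditional expectations. Every bucket then has about
$1/s$ of the points. The choices being fixed are signs that have no
effect on the covering property.

Groups need not exist, but when they are missing there is a dense
cluster, which fits in a smaller ball. To find groups or a cluster
quickly, we cut the set into small batches that all resemble the whole
set under a polynomial kernel. A greedy search in each batch either
groups almost all of it or exposes a cluster of the whole set. We
recurse on buckets and on clusters. The radius can shrink only a bounded
number of times before it becomes negligible.

\subsection{Groups as distance witnesses}

A group has mean close to the center of the current ball, and variance
close to the squared radius. It is therefore a witness in the sense
of~\cite{hm}, and it remains one until very few members are left. At
that moment we move the survivors to a separate child. That child
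receives only a few points per group, so it is as small as a bucket.

\subsection{One schedule for three tasks}

We must still support insertions, find a ball of the right size, and
maintain a pair. All three use one schedule of background jobs. Each job
is responsible for the points that were \emph{marked} in a window of
time. An insertion marks the new point. A job that cannot handle a point
marks it again, which passes it to a later job.

\section{Model and notation}
\label{sec:model}

\paragraph{Points and operations.}
The structure starts empty. Each insertion creates a new point, even
if its coordinates have occurred before, and the point is \emph{active}
until it is deleted. We assume $d\ge2$ and put
$L=\lceil\log_2(2n)\rceil$. Field operations, comparisons, and word
operations have unit cost, and space is counted in cells. Dictionaries
are balanced search trees. We need no square roots: bisection between
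$\|v\|_\infty$ and $d\|v\|_\infty$ gives $\|v\|$ to any required
relative accuracy.

\paragraph{Parameters.}
The filters depend on rationals $0<g<1$ and $\xi>0$. Put
\begin{equation}\label{eq:exponents}
 \sigma=\frac{(\xi-g)^2}{1-g^2},\qquad
 \tau=\frac{(1-g\xi)^2}{1-g^2},\qquad
 I=\frac{1+\xi^2-2g\xi}{1-g^2}=1+\sigma=\xi^2+\tau.
\end{equation}
Hidden constants may depend on $(g,\xi)$, uniformly on compact sets.
Let $1/\eps$ be a sufficiently large integer. Let $b$ be the least power
of four with $b\ge\eps^{-3}\lceil\log_2(dL/\eps)\rceil$, and let $s$ be
an integer with
\[
 \tfrac12e^{\eps^2b/2}\le s\le e^{\eps^2b/2}.
\]
Then $s=(dL/\eps)^{\Theta(1/\eps)}$. Hence every fixed polynomial in
$d,L,b,1/\eps$ is at most $s^{O(\eps)}$. Also, for bounded $\alpha$,
\begin{equation}\label{eq:power}
 \bigl(1-\alpha\eps^2\pm O(\eps^3)\bigr)^{b/2}=s^{-\alpha\pm O(\eps)}.
\end{equation}

\section{Geometric preliminaries}

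A vector is \emph{near-unit} if its squared norm lies in
$[1-\eps/2,1]$. A \emph{group} is a set of $s$ near-unit vectors whose
pairwise inner products are at most $\eps^2$. Define
\[
 c_+=\sqrt{\frac{1+g}{1-2\eps}},\qquad
 c_-=\sqrt{\frac{1+2\eps}{1-g-\eps}}.
\]
The next lemma says that a target is either correlated with the search
direction or can be replaced by a member of any group. Part (a) is the
variance argument of~\cite{hm} in the form we need.

\begin{lemma}[Witnesses]\label{lem:witness}
Let $G$ consist of at least $\eps^{-2}$ members of one group. Let $x^*$
be near-unit and $y\in\R^d$.
\begin{enumerate}
\item[(a)] If $\ip{x^*}{-y}\le g\|y\|$, then
 $\|x^*-y\|\le c_+\max_{x\in G}\|x-y\|$.
\item[(b)] If $\ip{x^*}{y}\le g\|y\|$, then
 $\min_{x\in G}\|x-y\|\le c_-\|x^*-y\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $E=1+\|y\|^2$, so that $2\|y\|\le E$. The mean $\bar x$ of $G$ has
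$\|\bar x\|^2\le1/|G|+\eps^2\le2\eps^2$, and thus
$|2\ip{\bar x}{y}|\le\sqrt2\eps E$. Since $\sqrt2+1/2<2$, the average
of $\|x-y\|^2$ over $G$ lies between $(1-2\eps)E$ and $(1+2\eps)E$.
In case (a), $\|x^*-y\|^2\le E+2g\|y\|\le(1+g)E$.
In case (b), $\|x^*-y\|^2\ge E-\eps/2-2g\|y\|\ge(1-g-\eps)E$.
\end{proof}

\section{Clusters and nearly orthogonal groups}

This section proves the decomposition. We start with the batches. The
construction combines merging and halving~\cite{cm} with greedy signs
for kernels~\cite{kl}. We keep both halves at each step, so the output
is a partition.

\begin{lemma}[Representative batches]\label{lem:batches}
Any $M=\Delta2^\ell$ vectors of norm at most one can be partitioned into
batches of size $\Delta$ so that each batch mean is within
$\ell/\sqrt\Delta$ of the overall mean. The algorithm uses only inner
products of the given vectors, $O(M\Delta\ell)$ in all.
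\end{lemma}
\begin{proof}
Use induction on $\ell$; the case $\ell=0$ is trivial. Partition each
half of the vectors recursively, and pair each batch
$v_1,\ldots,v_\Delta$ of the first half with a batch
$w_1,\ldots,w_\Delta$ of the second. The mean of their union is within
$(\ell-1)/\sqrt\Delta$ of the overall mean.

Choose the signs in $\sum_i\pm(v_i-w_i)$ in order, so that each term has
nonpositive inner product with the sum before it. The total has squared
norm at most $4\Delta$. The signs split the union into two batches whose
sums differ by at most $2\sqrt\Delta$ in norm. Each of their means is
therefore within $1/\sqrt\Delta$ of the mean of the union. One split
uses $O(\Delta^2)$ inner products.
\end{proof}

Put $\theta=1-\eps^4/8$.

\begin{lemma}[Decomposition]\label{lem:decompose}
Any $m\le n$ vectors in the unit ball can be partitioned, in time
$m\,s^{O(\eps^{-2})}$, into
\begin{itemize}
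\item at most $W=s^{O(\eps^{-2})}$ clusters, each with an enclosing
 ball of radius $\theta$;
\item some number of groups; and
\item at most $2m/s$ leftover vectors.
\end{itemize}
\end{lemma}
\begin{proof}
The vectors that are not near-unit form one cluster around the origin.
Remove them.

\emph{The kernel.}
Let $k=O(\eps^{-2}\log s)$ be least with
$((1+\eps^2)/(1+\eps^2/2))^k\ge4s^2$. For $x,y$ in the unit ball put
\[
 \phi(x)=2^{-k/2}(1,x)^{\otimes k},\qquad
 K(x,y)=\ip{\phi(x)}{\phi(y)}=\Bigl(\frac{1+\ip xy}2\Bigr)^k\in[0,1].
\]
Set $\kappa=s^{-2}((1+\eps^2)/2)^k$. Then $K(x,y)\ge s^2\kappa$ when
$\ip xy\ge\eps^2$, and $K(x,y)\le\kappa/4$ when $\ip xy\le\eps^2/2$.
Let $\Delta=\lceil(4L/\kappa)^2\rceil$. Both $1/\kappa$ and $\Delta$
are $s^{O(\eps^{-2})}$.

If at most $\Delta$ vectors remain, make each its own cluster.
Otherwise add dummy items, with $\phi=0$, until the number of items is
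$M=\Delta2^\ell<2m$. Then repeat the following round.

\emph{One round.}
Apply Lemma~\ref{lem:batches} to the vectors $\phi(x)$, evaluating inner
products through $K$. Every batch mean is within $\kappa/4$ of the
overall mean $\bar\phi$. In each batch, grow a set of real vectors with
pairwise inner products at most $\eps^2$. When it reaches size $s$,
set it aside as a group and start another. Stop when the current set
cannot be extended. If every batch has at most $\Delta/s$ ungrouped
vectors, output the groups. There are then at most $M/s\le2m/s$
leftovers.

Otherwise some batch has more than $\Delta/s$ ungrouped vectors. Each
has inner product greater than $\eps^2$ with a member of the last set,
possibly itself. That set has fewer than $s$ members, so one member $y$
accounts for at least $\Delta/s^2$ vectors. The average of $K(\cdot,y)$
over the batch is thus at least $\kappa$, and
$\ip{\phi(y)}{\bar\phi}\ge3\kappa/4$. It follows that at least
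$\kappa M/2$ of the remaining vectors, over all batches, satisfy
$\ip xy\ge\eps^2/2$. Each such $x$ has
\[
 \bigl\|x-\tfrac{\eps^2}2y\bigr\|^2
 \le1-\frac{\eps^4}2+\frac{\eps^4}4\le\theta^2.
\]
Make these vectors a cluster and replace them by dummies. Discard the
groups of this round and begin a new round.

At most $2/\kappa$ rounds end with a cluster, and each round takes time
$M\Delta\poly(d,k,L)$.
\end{proof}

\section{Angular search: filters with small buckets}

We build one covering family in dimension $b$, transfer it to dimension
$d$ through sketches, and then adapt the signs of the sketches to the
groups.

\subsection{A covering family in small dimension}

Call a vector of $\R^b$ \emph{regular} if its squared norm lies in
$[1-\eps,1+\eps]$.

\begin{lemma}[Covering family]\label{lem:cover}
In time $s^{O(\eps^{-3})}$ one can construct a list $Z$ of
$s^{I+O(\eps)}$ vectors in the unit ball of $\R^b$ such that, for all
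regular $x$ and $u$:
\begin{enumerate}
\item[(a)] at most $s^{\sigma+O(\eps)}$ entries $z$ satisfy
 $\ip zx\ge\eps$, and at most $s^{\tau+O(\eps)}$ satisfy
 $\ip zu\ge\xi\eps$;
\item[(b)] if $\ip xu\ge g-\eps$, some entry satisfies both inequalities.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\zeta=\eps^3$. The cubes centered at the points of the lattice
$(\zeta/\sqrt b)\mathbb Z^b$ tile space and have diameter $\zeta$.
Let $\Omega$ be the set of lattice points in the unit ball. Measure
volume relative to that ball. The cubes of $\Omega$ have total volume
between $(1-\zeta)^b$ and $(1+\zeta)^b$, which is $s^{\pm O(\eps)}$.
By the same comparison, the ball of radius two contains
$(1/\eps)^{O(b)}\le s^{O(\eps^{-3})}$ lattice points.

For lattice points $x',u'$ with squared norms in $[1-2\eps,1+2\eps]$,
define the \emph{caps}
\[
 \{z\in\Omega:\ip z{x'}\ge\eps-\zeta\},\qquad
 \{z\in\Omega:\ip z{u'}\ge\xi\eps-\zeta\}.
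\]
If also $\ip{x'}{u'}\ge g-2\eps$, define the \emph{wedge}
\[
 \{z\in\Omega:\ip z{x'}\ge\eps+\zeta,\ \ip z{u'}\ge\xi\eps+\zeta\}.
\]
Rounding $x$ or $u$ to the lattice changes its inner product with
$z\in\Omega$ by at most $\zeta$. So it suffices that $Z$ meet every
wedge and have few entries in every cap.

\emph{Caps.}
A cap of the first kind lies in a ball of squared radius
$1-(\eps-\zeta)^2/\|x'\|^2$. Its cubes therefore lie in a ball of squared
radius $1-\eps^2+O(\eps^3)$. By~\eqref{eq:power}, its density in
$\Omega$ is at most $s^{-1+O(\eps)}$. Likewise, a cap of the second kind
has density at most $s^{-\xi^2+O(\eps)}$.

\emph{Wedges.}
Let $z_0$ be the shortest vector with $\ip{z_0}{x'}\ge1$ and
$\ip{z_0}{u'}\ge\xi$. By the optimality conditions,
$z_0=\alpha x'+\alpha'u'$ with $\alpha,\alpha'\ge0$ and
$\|z_0\|^2=\alpha+\xi\alpha'$. With $\nu=1-2\eps/g$, this gives
\[
 \|z_0\|^2=2(\alpha+\xi\alpha')-\|\alpha x'+\alpha'u'\|^2
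 \le2(\alpha+\xi\alpha')-\nu(\alpha^2+2g\alpha\alpha'+\alpha'^2)
 \le I/\nu.
\]
The last step maximizes the quadratic over all $\alpha,\alpha'$.
Put $z_1=(\eps+\eps^2)z_0$, so that $\|z_1\|^2\le I\eps^2+O(\eps^3)$.

Let $E$ be a two-dimensional subspace containing $x'$ and $u'$.
Consider the points $z_1+v+w$ with
\[
 v\in E,\quad\|v\|\le\zeta,\qquad
 w\perp E,\quad\|w\|^2\le(1-\zeta)^2-(\|z_1\|+\zeta)^2.
\]
They have norm at most $1-\zeta$. Their inner products with $x'$ and
$u'$ are at least $\eps+\eps^2-2\zeta$ and $\xi(\eps+\eps^2)-2\zeta$.
Hence they all lie in cubes of the wedge. The unit ball is contained in
the product of the unit balls of $E$ and $E^\perp$, so these points have
relative volume at least $\zeta^2(1-I\eps^2-O(\eps^3))^{b/2}$. Every
wedge thus has density at least $s^{-I-O(\eps)}$.

\emph{Selection.}
Let $N$ be the number of caps and wedges; then $\log N\le s^{O(\eps)}$.
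Write $\mu_A$ for the density of a set $A$. Choose $t=s^{I+O(\eps)}$
with $t\mu_A>\ln N$ for every wedge $A$. For a list of $t$ elements of
$\Omega$, let $n_A$ count the entries in $A$, and put
\[
 \Phi=\sum_{\text{caps }A}\frac{2^{n_A}}{(1+\mu_A)^t}
     +\sum_{\text{wedges }A}\frac{\mathbf 1[n_A=0]}{(1-\mu_A)^t}.
\]
For independent uniform entries, each term has expectation one, and its
conditional expectations have closed forms. Fix the entries in turn
without increasing the conditional expectation~\cite{raghavan}. This
takes time polynomial in $N,t,|\Omega|$ and ends with $\Phi\le N$.
A missed wedge would contribute at least $e^{t\mu_A}>N$, so none is
missed. Every cap has $n_A\le2t\mu_A+\log_2N$. Since $I-1=\sigma$ and
$I-\xi^2=\tau$, part (a) follows.
\end{proof}

\subsection{Filters in the original dimension}

Fix matrices $H_1,\ldots,H_J\in\{\pm1\}^{b\times d}$ such that, for
uniform $j$, the entries of $H_j$ are unbiased and four-wise independent.
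Such a list with $J=\poly(bd)$ can be constructed in polynomial
time~\cite{abi}. For $\Sigma\in\{\pm1\}^{b\times d}$, let
$\Pi_j=(\Sigma\circ H_j)/\sqrt b$, where $\circ$ is the entrywise product.

A \emph{filter} is a pair $(j,z)$ with $1\le j\le J$ and $z\in Z$. There
are $F=s^{1+\sigma+O(\eps)}$ filters. The filter \emph{holds} $x$ if
$\Pi_jx$ is regular and $\ip z{\Pi_jx}\ge\eps$. It is \emph{visited} by
$u$ if $\Pi_ju$ is regular and $\ip z{\Pi_ju}\ge\xi\eps$.

\begin{lemma}[Coverage for all signs]\label{lem:filters}
For every $\Sigma$, each vector is held by at most $s^{\sigma+O(\eps)}$
filters and visits at most $s^{\tau+O(\eps)}$ filters. If $x,u$ are
near-unit and $\ip xu\ge g-\eps/2$, then $u$ visits a filter that
holds $x$.
\end{lemma}
\begin{proof}
The counts follow from Lemma~\ref{lem:cover}(a) and $J\le s^{O(\eps)}$.
For uniform $j$, the entries of $\Sigma\circ H_j$ are still unbiased and
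four-wise independent. As in~\cite{ams}, for $\|v\|,\|w\|\le1$ the
variable $\ip{\Pi_jv}{\Pi_jw}$ then has mean $\ip vw$ and variance
\[
 \frac1b\sum_{i<i'}(v_iw_{i'}+v_{i'}w_i)^2\le\frac2b.
\]
It deviates by more than $\eps/2$ with probability at most
$8/(\eps^2b)<1/3$. So some $j$ preserves all of
$\|x\|^2,\|u\|^2,\ip xu$ to within $\eps/2$. Apply
Lemma~\ref{lem:cover}(b) to $\Pi_jx$ and $\Pi_ju$.
\end{proof}

\subsection{Choosing the signs}

\begin{lemma}[Small buckets]\label{lem:light}
Given $N$ groups, one can find $\Sigma$ in time $Ns^{O(1/\eps)}$ so that
every filter holds at most $Ns^{O(\eps)}$ of their $Ns$ vectors.
\end{lemma}
\begin{proof}
Let $r=1/\eps$. Consider a filter $f=(j,z)$ and an $r$-element subset
$T$ of one group. The sum $w$ of $T$ has
$\|w\|^2\le r+r^2\eps^2=r+1$. For $k\le b$ and $i\le d$, put
$\omega_{ki}=\eps\sqrt b\,z_k(H_j)_{ki}w_i$. Then
\[
 \sum_{k,i}\Sigma_{ki}\omega_{ki}=\eps b\ip z{\Pi_jw},\qquad
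 \sum_{k,i}\omega_{ki}^2\le\eps^2b(r+1).
\]
If $f$ holds all of $T$, the first sum is at least $\eps^2br$. In that
case $\cosh\omega\le e^{\omega^2/2}$ gives
\[
 \prod_{k,i}(1+\Sigma_{ki}\tanh\omega_{ki})
 =\prod_{k,i}\frac{e^{\Sigma_{ki}\omega_{ki}}}{\cosh\omega_{ki}}
 \ge e^{\eps^2b(r-1)/2}\ge s^{r-1}.
\]
Using Taylor polynomials of the exponential, compute $t_{ki}$ between
$0$ and $\tanh\omega_{ki}$ and within $1/(2bd)$ of the latter. Define
$Y_{f,T}=\prod_{k,i}(1+\Sigma_{ki}t_{ki})$. Each of its factors is at
least $1-1/(2bd)$ times the corresponding factor above. So
$Y_{f,T}\ge0$ always, and $Y_{f,T}\ge s^{r-1}/2$ when $f$ holds all
of $T$.

For uniform $\Sigma$, each $Y_{f,T}$ has expectation one. Given some of
the signs, its conditional expectation is the product of the factors
already fixed. We can therefore fix the signs in turn, within the stated
time, so that $\sum_{f,T}Y_{f,T}\le FNs^r$. At most $2FNs$ pairs $(f,T)$
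then have $f$ holding all of $T$.

Fix $f$, and let $m_G$ be the number of vectors it holds from group $G$.
We have shown that $\sum_G\binom{m_G}r\le2FNs$. Since
$\binom mr\ge(m/r)^r$ for $m\ge r$, every group satisfies
$m_G\le r+r\binom{m_G}r^{1/r}$. By concavity,
\[
 \sum_Gm_G\le Nr\bigl(1+(2Fs)^{1/r}\bigr)\le Ns^{O(\eps)}.\qedhere
\]
\end{proof}

\section{From fixed sets to fully dynamic diameter}

We describe the schedule first. We then use it to search inside a given
ball, to choose that ball, and to maintain a pair.

\subsection{Marks and background jobs}

The schedule is a form of the logarithmic method with background
rebuilding~\cite{bs,ovl}. Let $M$ bound the number of active points, and
put $\ell=\lceil\log_2M\rceil$. Number the updates as steps $1,2,\ldots$.
In each step at most $\beta\ge1$ active points receive a \emph{mark}.
An inserted point is always marked in the step of its insertion.

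After step $T$, a \emph{job of level $i$} starts for each $0\le i\le\ell$
such that $2^i$ divides $T$. Its \emph{birth set} consists of the points
that are active after step $T$ and were marked in a step of
$(T-2^{i+2},T]$. For $i=\ell$, it consists of all points active after
step $T$. In both cases its size is at most $\min\{M,4\beta2^i\}$.
The job is \emph{pending} during steps $T+1,\ldots,T+2^i$. It
\emph{serves} after each step $t$ with $T+2^i\le t<T+2^{i+1}$, and is
then discarded. It sees fewer than $2^{i+1}$ deletions.

A job does its construction in the first half of its pending period, at
an even rate. In the second half it replays the deletions made since
step $T$, two per step, which clears the backlog. After that it processes
each deletion at once. For $i=0$, both halves take place in one step.

We keep a log of the marks, updates, and deleted points of the last
$O(M)$ steps, and record when each point was deleted. A job lists its
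birth set from this log with $O(\beta2^i)$ dictionary operations. At
level $\ell$ it applies the logged updates to the previous birth set.
Each level has two reserved blocks of memory that its jobs use in turn,
so discarding a job costs nothing.

\begin{lemma}[Every mark is served]\label{lem:marks}
Suppose $p$ is active after step $t$ and was marked in step $t_0<t$.
Then $p$ is in the birth set of a serving job with start time $T\ge t_0$.
\end{lemma}
\begin{proof}
The serving job of level $i$, if there is one, has start time
$T_i=2^i(\lfloor t/2^i\rfloor-1)$. Since $T_0=t-1\ge t_0$, there is a
largest $i\le\ell$ with $T_i\ge t_0$. The point $p$ is active after step
$T_i$. If $i=\ell$ we are done. Otherwise
$t_0>T_{i+1}>t-2^{i+2}>T_i-2^{i+2}$, so the mark lies in the window of
level $i$.
\end{proof}

\begin{lemma}[Adding insertions]\label{lem:insert}
Suppose a deletion-only structure is built in time $A$ per point and
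deletes in time $A$, where $A\ge d+\log(2M)$. Then $O(\log(2M))$ such
structures can be maintained under insertions and deletions in
worst-case time $O(A\log(2M))$ per update. The serving structures contain
only active points, and contain all of them except possibly the one
just inserted.
\end{lemma}
\begin{proof}
Mark only inserted points, so $\beta=1$. Each job builds the structure
on its birth set. This is $O(2^iA)$ work, or $O(A)$ per step and level.
Apply Lemma~\ref{lem:marks}.
\end{proof}

\subsection{Searching inside a ball}

Write $\mathcal P=s^{O(\eps^{-7})}=(dL/\eps)^{O(\eps^{-8})}$.

\begin{proposition}[Search with a small additive error]\label{prop:ball}
Let $m\le n$. Up to $m$ points in a given ball of radius $R_0$ can be
maintained deterministically with worst-case update time
$m^{\sigma+O(\eps)}\mathcal P$, query time $m^{\tau+O(\eps)}\mathcal P$,
and space $m^{1+\sigma+O(\eps)}\mathcal P$. If the set is nonempty, a
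query $q\in\R^d$ returns active points $p_+,p_-$ such that every active
$p^*$ satisfies
\[
 \|p^*-q\|\le c_+\|p_+-q\|+2\eps^3R_0,\qquad
 \|p_--q\|\le c_-\|p^*-q\|+2\eps^3R_0.
\]
\end{proposition}
\begin{proof}
If $R_0=0$, a list suffices. Otherwise choose an integer
$a=s^{1-O(\eps)}$ so that $s/a$ is at least $2+\eps^{-2}$ and at least
the factor $s^{O(\eps)}$ in Lemma~\ref{lem:light}. Choose
$h_0=O(\eps^{-5})$ with $\theta^{h_0}\le\eps^3$.

For $i\ge0$ and $0\le h\le h_0$ we define a fully dynamic structure
$\mathcal D(i,h)$. It stores at most $a^i$ points, and never more
than $n$, from a given ball with center $o$ and radius
$R=\theta^{h_0-h}R_0$. If $i=0$ or $h=0$, it keeps a dictionary and
answers with any active point. Otherwise it is obtained by applying
Lemma~\ref{lem:insert} to the deletion-only structure below. A query
then examines all serving structures and the newest point.

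\emph{Construction.}
Let $S$ be the birth set, and represent $p\in S$ by $x_p=(p-o)/R$.
Decompose these vectors by Lemma~\ref{lem:decompose}, and choose $\Sigma$
for the groups by Lemma~\ref{lem:light}. Create three kinds of children
and fill them by insertions.
\begin{itemize}
\item Each cluster has a child $\mathcal D(i,h-1)$, whose ball is the
 enclosing ball of that cluster.
\item Each filter has a child $\mathcal D(i-1,h)$ with the same ball.
 It stores the grouped points that the filter holds.
\item One \emph{spill child} $\mathcal D(i-1,h)$, with the same ball,
 stores the leftover points.
\end{itemize}

\emph{Deletion.}
Delete the point from its group and from each child that contains it.
A group is \emph{live} while it has at least $\eps^{-2}$ active members.
When it ceases to be live, insert its remaining members into the spill
child. Keep the live groups in a list.

There are at most $|S|/s$ groups. So a filter child receives at most
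$|S|/a$ points, and the spill child at most
$(2+\eps^{-2})|S|/s\le|S|/a$. All capacities are respected.

\emph{Query.}
Scan one live group, if there is one. Query every cluster child and the
spill child. Let $y=(q-o)/R$. If $y\ne0$, compute a near-unit positive
multiple $u$ of $y$, and query the child of each filter visited by $u$
or by $-u$. Return the farthest and the nearest of the points found.

\emph{Correctness.}
Use induction on $i+h$. For $i=0$ the answer is exact. For $h=0$ any two
points are within $2\eps^3R_0$. Otherwise $p^*$ is the newest point or
lies in a serving structure. If it lies in a cluster child or the spill
child of that structure, induction applies. If not, it belongs to a live
group, so $x^*=x_{p^*}$ is near-unit and some live group was scanned.

If $\ip{x^*}{-y}\le g\|y\|$, Lemma~\ref{lem:witness}(a) gives the first
inequality. Otherwise $y\ne0$ and $\ip{x^*}{-u}\ge g\|u\|\ge g-\eps/2$.
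By Lemma~\ref{lem:filters}, a queried filter child contains $p^*$, and
induction applies. The second inequality follows in the same way from
Lemma~\ref{lem:witness}(b), with $u$ in place of $-u$. In each case the
guarantee is inherited unchanged from one child or proved directly, so
errors do not accumulate.

\emph{Resources.}
Let $U,Q,V$ be the update time, query time, and space. Outside the
children, the construction work per point and the work per operation
are at most $P_0=s^{O(\eps^{-2})}$. This includes testing all $F$
filters. Lemmas~\ref{lem:filters} and~\ref{lem:insert} give, for some
$\lambda=s^{O(\eps)}$,
\begin{align*}
 U(i,h)&\le\lambda\bigl(P_0+U(i,h-1)+s^\sigma U(i-1,h)\bigr),\\
 Q(i,h)&\le\lambda\bigl(P_0+WQ(i,h-1)+s^\tau Q(i-1,h)\bigr),\\
 V(i,h)&\le\lambda\bigl(P_0a^i+WV(i,h-1)+s^{1+\sigma}V(i-1,h)\bigr).
\end{align*}
The factor $\lambda$ also covers the at most $\eps^{-2}$ spill insertions
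caused by one deletion. By induction, $U,Q,V$ are at most
$P_0(3\lambda)^{i+h}W^h$ times $s^{\sigma i}$, $s^{\tau i}$, and
$s^{(1+\sigma)i}$, respectively.

The root is $\mathcal D(i_0,h_0)$ with $i_0=\lceil\log_am\rceil$. We have
$s^{i_0}\le s\,m^{1+O(\eps)}$ and
$(3\lambda)^{i_0}\le(s^{i_0})^{O(\eps)}$, while
$(3\lambda W)^{h_0}=s^{O(\eps^{-7})}$. This proves the bounds. The list
$Z$ and the matrices $H_j$ are computed once, within the time bound of
the first update.
\end{proof}

\subsection{Choosing the ball}

The additive error is harmless if the farthest distance is comparable
to the radius. Deleting outliers could destroy this relation, so each
job sets its outliers aside first. Deterministic algorithms for this
task are known~\cite{narayanan}; we include a short one.

\begin{lemma}[A ball without outliers]\label{lem:robust}
Let $|S|\ge10k$, and let $r^*$ be the least radius of a ball containing
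$|S|-k$ points of $S$. In time $O(|S|d\log d)$ one can find a ball of
radius at most $4r^*$ containing $|S|-k$ points.
\end{lemma}
\begin{proof}
Let $o^*$ be an optimal center. Most points are within $r^*$ of $o^*$,
so the coordinatewise median $o$ has error
$e=\|o-o^*\|\le\sqrt d\,r^*$. The $|S|-k$ points nearest to $o$ are
within $e+r^*$ of $o$, and hence within $2e+r^*$ of $o^*$. At most a
ninth of them lie outside the optimal ball. Their mean is therefore
within $r^*+2e/9$ of $o^*$.

Replace $o$ by this mean and repeat. After $\lceil\log_2d\rceil$ rounds,
$e\le(9/7+d^{-3/2})r^*\le2r^*$. The nearest $|S|-k$ points are now within
$3r^*$ of $o$. Round their largest distance up by a factor of at most
$4/3$. Each round uses linear-time selection.
\end{proof}

The following interface covers both $c<\sqrt2$ and the endpoint.
A \emph{$c$-index} is built from an integer $k\ge1$ and a set $S'$ in a
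ball of radius $R$. It may \emph{reject} at most $Xk$ points during
construction, where $X\ge1$, and it must support $k$ deletions.
A query $q$ returns an active point $p$ such that
\[
 c\|p-q\|\ge\|p^*-q\|
 \quad\text{for each active, unrejected $p^*\in S'$ with }
 \|p^*-q\|\ge R/4.
\]
If there is no such $p^*$, it may return nothing. Let $A\ge d\log d+L$
bound the construction time per point and the deletion time, and let $Q$
bound the query time.

\begin{lemma}[From an index to farthest neighbors]\label{lem:scale}
A $c$-index gives a fully dynamic structure for factor-$c$ farthest
neighbors with worst-case update time $O(XAL^2)$ and query time
$O((Q+Xd)L)$. It uses $O(L)$ indexes and $O(n(d+XL))$ further cells.
\end{lemma}
\begin{proof}
Run the schedule with $M=n$. A job of level $i$ with birth set $S$ puts
$k=2^{i+1}$. If $|S|<10k$, it marks all of $S$. Otherwise it builds an
index on the $|S|-k$ points given by Lemma~\ref{lem:robust}. It marks the
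other $k$ points and the points that the index rejects. These $O(X2^i)$
marks are spread evenly over the second half of the pending period, and
points already deleted are skipped.

Each level issues $O(X)$ marks per step, whatever the sizes of the birth
sets. Thus $\beta=O(XL)$. A job does $O(\beta2^iA)$ work, which gives the
update bound. A query asks all serving indexes, scans the points marked
in the last step, and returns the farthest point found.

Let $p^*$ be a farthest active point, and let $t_0$ be the step of its
latest mark. If this is the last step, $p^*$ is scanned. Otherwise
Lemma~\ref{lem:marks} gives a serving job with start time $T\ge t_0$ and
$p^*\in S$. That job has issued all its marks, and did so after step $T$.
So it did not mark $p^*$, and $p^*$ is an unrejected point of its index.
At least $|S|-k$ points of $S$ are still active, and they all lie within
$\|p^*-q\|$ of $q$. Hence $\|p^*-q\|\ge r^*\ge R/4$, and the guarantee of
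the index applies.
\end{proof}

\subsection{Maintaining a pair}

We adapt Eppstein's ordered-path technique~\cite{eppstein}. The marks
make its update bound hold in the worst case.

\begin{lemma}[From farthest neighbors to diameter]\label{lem:pair}
Suppose a fully dynamic structure for factor-$c$ farthest neighbors has
worst-case update and query time $A\ge d+L$. Then a factor-$c$ diameter
pair can be maintained in worst-case time $O(AL^2)$ per update, using
$O(L)$ copies of the structure and $O(n(d+L))$ further cells.
\end{lemma}
\begin{proof}
Run a new instance of the schedule with $M=n$. One copy of the structure
always stores the current set. Each level owns two more copies.

\emph{The edges of a job.}
Consider a job of level $i$ with start time $T$ and birth set $S$. It
applies $2^i$ logged updates to its first copy, which then stores the set
$P_T$ of points active after step $T$. It creates directed edges in two
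rounds.
\begin{enumerate}
\item Remove $S$ from the first copy. For each $p\in S$ in turn, as long
 as the copy is nonempty, query $p$, add an edge from $p$ to the answer,
 and remove the answer. Let $S'$ be the set of answers. Reinsert
 $S\cup S'$.
\item Insert $S\cup S'$ into the second copy, and start at any of these
 points. Remove the current point, query it, add an edge to the answer,
 and move to the answer. Stop when the copy is empty.
\end{enumerate}
For all distinct $p\in S$ and $p'\in P_T$, some edge of length at least
$\|p-p'\|/c$ has tail $p$ or $p'$. Indeed, if $p'\notin S\cup S'$, then
$p'$ was present when $p$ was queried in the first round. Otherwise take
the second-round edge out of whichever of the two was reached first.
Each point is the head of at most two edges and the tail of at most two.

\emph{Updates.}
The job keeps its edges in a heap by length. When it processes a
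deletion, it removes the edges at that point. It also marks the active
tails of the edges whose head was deleted. Thus $\beta=O(L)$. A job
performs $O(\beta2^i)$ operations, so all jobs together perform $O(L^2)$
per step.

At the end of a step, query the current copy with each point marked in
that step. Report the longest of these pairs and of the heap maxima of
the serving jobs. If no pair has positive length, report any two active
points, or no pair if there are fewer than two.

\emph{Correctness.}
Let $p,p'$ realize the diameter. Let $t_0$ be the latest step in which
either was marked, say $p$. If $t_0$ is the current step, the query with
$p$ gives a long enough pair. Otherwise Lemma~\ref{lem:marks} gives a
serving job with $T\ge t_0$ and $p\in S$. The point $p'$ was inserted no
later than $t_0$, so $p'\in P_T$. The job therefore created an edge of
length at least $\|p-p'\|/c$ with tail $p$ or $p'$. Had its head been
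deleted, the tail would have been marked after step $T$, contrary to the
choice of $t_0$. So the edge is still in the heap.
\end{proof}

\subsection{The exact endpoint}

One chain of cores gives a factor slightly above $\sqrt2$. The bound is
nearly tight only if the core radius is almost exactly half the farthest
distance. We put each point in two cores of different radii, so the
bound cannot be nearly tight for both.

\begin{lemma}[An index at $\sqrt2$]\label{lem:endpoint}
There is a deterministic $\sqrt2$-index with $X=O(d^5L)$, $A=O(d^3L^2)$,
$Q=O(d^6L^3)$, and space $O(nd^3)$.
\end{lemma}
\begin{proof}
The case $R=0$ is trivial, so scale to $R=1$. Put $\delta=(1000d)^{-2}$.

\emph{Chains.}
The \emph{chain} of a set $B\subseteq S'$ is built as follows. If
$|B|<k/\delta$, reject $B$ and stop. Otherwise let $o$ be the mean of
$B$, and let $V\le1$ be the average of $\|p-o\|^2$ over $B$. The
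\emph{core} consists of the points of $B$ within $r=\sqrt{V+\delta}$ of
$o$. Build a balanced binary tree whose leaves are the points of $B$,
remove the core from $B$, and repeat. By Markov's inequality, $|B|$
shrinks by a factor of at least $1+\delta$ each time. So the chain has
$O(L/\delta)$ trees, with $O(|B|/\delta)$ leaves in all.

Each tree node stores the number of its active leaves, their sum, and
the sum of their squared norms. These determine their average squared
distance from any $q$. Walking down to the nonempty child with the larger
average finds, in time $O(dL)$, an active point whose squared distance is
at least the average at the root.

\emph{The index.}
Build the chain of $S'$. Split each core into $2d$ parts, according to
the position and sign of a largest coordinate of $p-o$ in absolute value.
Build the chain of each part. A query searches every tree and returns
the farthest point found.

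There are $O(dL/\delta)$ chains, so $X=O(dL/\delta^2)$. There are
$O(dL^2/\delta^2)$ trees, with $O(|S'|/\delta)$ leaves in all, and each
point is in $O(L/\delta)$ of them. This gives the stated resources.

\emph{Two radii.}
An unrejected point $p^*$ lies in a core of the first chain, with radius
$r_1$, and in a core of the chain of its part, with radius $r_2$. Let $o$
be the center of the first core and $e$ the signed coordinate vector of
the part. For $p$ in the part, $x=p-o$ satisfies $\|x\|\le r_1$ and
$\ip xe\ge\|x\|/\sqrt d$. Hence
\[
 \Bigl\|x-\frac{r_1}{\sqrt d}e\Bigr\|^2
 \le\|x\|^2-\frac{2r_1\|x\|}d+\frac{r_1^2}d
 \le\Bigl(1-\frac1d\Bigr)r_1^2,
\]
by convexity in $\|x\|$ and $d\ge2$. The variance of a set is at most the
squared radius of any enclosing ball. Therefore
\begin{equation}\label{eq:radii}
 r_2^2\le(1-1/d)r_1^2+\delta.
\end{equation}

\emph{The guarantee.}
Let $p^*$ be active with $D=\|p^*-q\|\ge1/4$. Suppose that the answer has
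squared distance less than $D^2/2$. Consider either core of $p^*$, with
its $B,o,V,r$, and put $\rho=\|q-o\|$. Initially the average of
$\|p-q\|^2$ over $B$ is $V+\rho^2$. Each term is at most
$(D+2)^2\le81D^2$, and at most $k\le\delta|B|$ terms have been deleted.
Hence $V+\rho^2-81\delta D^2<D^2/2$. Since $\delta\le16\delta D^2$, we get
$r^2+\rho^2<D^2/2+97\delta D^2$. Also $r+\rho\ge D$, so
\[
 (r-D/2)^2+(\rho-D/2)^2=r^2+\rho^2-D(r+\rho)+D^2/2<97\delta D^2.
\]
Thus $r_1$ and $r_2$ are both within $D/(100d)$ of $D/2$, and
$r_1^2-r_2^2\le D^2/(50d)$. But~\eqref{eq:radii} gives
$r_1^2-r_2^2\ge r_1^2/d-16\delta D^2\ge D^2/(5d)$, a contradiction.
\end{proof}

\section{Limits on the update exponent}
\label{sec:limits}

Fix $0<g<1$. In the \emph{random near-neighbor instance}, the data are
$n$ independent uniform points of $\{\pm1\}^d$, with
$d=\lceil\log^2n\rceil$. A query is a data point with each coordinate
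flipped independently with probability $(1-g)/2$. The task is to recover
that data point.

\begin{proposition}[A reduction from the random instance]
Let $c^2-1<g<1$. A dynamic factor-$c$ diameter structure with capacity
$n+1$ and update time $U$ solves the random instance with preprocessing
time $O(nU)$ and query time $O(U)$. Its error probability grows by $o(1)$.
\end{proposition}
\begin{proof}
Insert the data. For a query $q$, insert $-q$, read the pair, and delete
$-q$. By Hoeffding's inequality and a union bound, with probability
$1-o(1)$ the point $-q$ has squared distance $(2+2g\pm o(1))d$ from the
source of $q$, and all other pairs have squared distance $(2\pm o(1))d$.
Since $1+g>c^2$, only the first pair is a valid answer.
\end{proof}

For \emph{list-of-points} structures, a model that captures hashing and
filtering on this instance, space $n^{1+\sigma}$ and query time $n^\tau$
require $\sqrt\tau+g\sqrt\sigma\ge\sqrt{1-g^2}-o(1)$~\cite{alrw}.
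An update exponent below $2/c^2-1$ would violate this inequality for $g$
slightly above $c^2-1$. It would therefore need a method outside that
model. This is not an unconditional lower bound. Function inversion
does leave the model, but its known gains occur near linear
space~\cite{mccauley,hm}.

\section{Parameter choices and final resource bounds}
\label{sec:final}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:far}]
Let $g_0=c^2-1$, and let $\sigma_0,\tau_0$ be the given admissible pair.
Formula~\eqref{eq:exponents} gives this pair at $g=g_0$ and
$\xi_0=g_0+\sqrt{\sigma_0(1-g_0^2)}$. Choose a rational $\xi$ within
$\eps$ of $\xi_0$, and a rational $g=g_0-O(\eps)$ such that
$c_+\le(1-8\eps^3)c$. The exponents are smooth in $(g,\xi)$, so they
change by $O(\eps)$.

Apply Proposition~\ref{prop:ball} with $R_0=R$. When
$\|p^*-q\|\ge R/4$, its additive error is at most $8\eps^3\|p^*-q\|$.
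It is therefore a $c$-index that rejects nothing, and it is built by
insertions. Lemmas~\ref{lem:scale} and~\ref{lem:pair} now give the
exponents of Theorem~\ref{thm:far}, with overhead
\begin{equation}\label{eq:overhead}
 n^{O(\eps)}(dL/\eps)^{O(\eps^{-8})}.
\end{equation}
Take $\eps$ to be a small constant multiple of $\min\{\eta,1\}$. The power
of $L$ is then $O(n^{\eta/2})$, so~\eqref{eq:overhead} is at most
$n^\eta\poly_{c,\eta}(d)$. Theorem~\ref{thm:main} is the case $\xi_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:endpoint}]
Lemmas~\ref{lem:endpoint} and~\ref{lem:scale} give factor-$\sqrt2$
farthest neighbors with update time $O(d^8L^5)$, query time $O(d^6L^4)$,
and space $O(nd^5L^2)$. Apply Lemma~\ref{lem:pair}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:overhead}]
All three theorems have overhead~\eqref{eq:overhead}; for
Theorem~\ref{thm:near} see Appendix~\ref{app:near}. This gives the degree
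bound. If $d=n^{o(1)}$, take $\eps=1/\lceil1/\gamma\rceil$, which is small
enough for large $n$. Then $\log(dL/\eps)=O(\gamma^9\log n)$,
so~\eqref{eq:overhead} is $n^{O(\gamma)}$.
\end{proof}

\appendix
\section{A near-neighbor consequence}
\label{app:near}

Proposition~\ref{prop:ball} already returns a near point. To use it, we
must place the data in a ball that is not much larger than the search
radius. We do this with shifted grids~\cite{chan}, followed by an
embedding that preserves short distances and truncates long ones.
Randomized embeddings of this kind appear in~\cite{brs}.

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Scale so that $r=1$. By Lemma~\ref{lem:insert}, a deletion-only structure
suffices.

\emph{Cells.}
Take $d+1$ grids of side $2(d+1)$, shifted by $2j(1,\ldots,1)$ for
$0\le j\le d$. In each coordinate, the walls are at the even integers,
and each wall belongs to one grid. If $\|p-q\|\le1$, each coordinate
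separates $p$ from $q$ in at most one grid. So they share a cell in some
grid. We build a structure for each nonempty cell, with capacity equal
to its population, and keep these cells in a dictionary. A query searches
its $d+1$ cells and returns the nearest answer.

\emph{The embedding.}
Move a corner of the cell to the origin. Let $h$ range over a list of
$J'=\poly(d)$ vectors in $\{\pm1\}^d$ with unbiased, four-wise independent
entries. Points of the cell satisfy $|\ip hp|\le2d(d+1)$. Put
$T=\eps^{-2}$, and let $y$ range over the multiples of $1/\eps$ with
$|y|\le2d(d+1)+T$. Define
\[
 \chi(t)=\bigl(\max\{0,T-|t-y|\}\bigr)_y,\qquad
 \psi(p)=\bigl(\chi(\ip hp)\bigr)_h.
\]
The dimension of $\psi(p)$ is $\poly(d/\eps)$.

At most $2/\eps$ coordinates of $\chi(t)$ are nonzero, and each has
slope at most one in absolute value. Hence
$\|\chi(t)\|^2\le(2/\eps)T^2$ and
$\|\chi(t)-\chi(t')\|^2\le(2/\eps)(t-t')^2$. For a lower bound, let
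$t<t'$ be in the above range and put $w=\min\{t'-t,1/\eps\}$. Every
coordinate with $y\in[t-T+w,t]$ or $y\in[t',t'+T-w]$ changes by at least
$w$. Each of these intervals contains at least $1/\eps-1$ values of $y$.
Thus
\[
 \|\chi(t)-\chi(t')\|^2\ge(2/\eps)(1-\eps)\min\{(t-t')^2,\eps^{-2}\}.
\]

Measure embedded lengths in units of $\sqrt{2J'/\eps}$. Averaging over
$h$ gives $\|\psi(p)\|\le\eps^{-2}$ and
$\|\psi(p)-\psi(q)\|\le\|p-q\|$. Now suppose $\|p-q\|\ge c$, and let $v$
be the positive multiple of $p-q$ of length $c$. We have
$\mathbb E_h\ip hv^2=c^2$ and $\mathbb E_h\ip hv^4\le3c^4$. Since
$\min\{x,\eps^{-2}\}\ge x-\eps^2x^2$ for $x\ge0$,
\begin{equation}\label{eq:embed}
 \|\psi(p)-\psi(q)\|^2
 \ge(1-\eps)\,\mathbb E_h\min\{\ip hv^2,\eps^{-2}\}
 \ge(1-\eps)(c^2-3\eps^2c^4).
\end{equation}

\emph{The search.}
Store the embedded points of the cell by Proposition~\ref{prop:ball},
with $R_0\in[\eps^{-2},2\eps^{-2}]$. If a point of the cell is within
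distance one of $q$, the answer has embedded distance at most
$c_-+4\eps$. Choose $g=1-1/c^2-O(\eps)$ so that $(c_-+4\eps)^2$ is smaller
than the right side of~\eqref{eq:embed}. The answer then has true distance
less than $c$.

Choose $\xi$ and $\eps$ as in Section~\ref{sec:final}. In each grid the
cell populations sum to at most $n$, so the space bounds of the cells sum
to at most the bound for $n$ points. Replacing $d$ by $\poly(d/\eps)$
leaves the form of~\eqref{eq:overhead} unchanged.
\end{proof}

\end{document}
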